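\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\hh}{\mathfrak h}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\title{Hopf Links and Well-Posedness of Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
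\begin{abstract}
We determine the isotopy classes of closed surfaces in $\R^3$ in which mean curvature flow has only spherical and cylindrical singularities. They are the classes of surfaces that do not separate the two components of a Hopf link. In these classes the flow through singularities is unique and depends continuously on the initial surface. This extends the well-posedness theorem for two-spheres to all knotted tori and to infinitely many classes of every positive genus. More generally, we define an isotopy invariant $\hh(M)$ and prove that a compact or asymptotically conical shrinker of positive genus occurs in the class of $M$ if and only if its genus is at most $\hh(M)$. Fattening and arbitrarily large genus increase occur in every class for which $\hh$ is large.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The mean curvature flow of a smooth closed surface in $\R^3$ need not be unique after its first singularity. The level set flow can fatten, as shown by Ilmanen--White \cite{IW} and Lee--Zhao \cite{LZ}. Recently Chen \cite{Chen}, using expanders of Hoffman--Mart\'in--White \cite{HMW}, found a closed surface with continuations of arbitrarily large genus, contrary to Ilmanen's genus-reduction conjecture \cite{IlmanenLectures}.

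Neither phenomenon occurs for a two-sphere. By work of Bamler--Kleiner \cite{BK}, Brendle \cite{Brendle}, Choi--Haslhofer--Hershkovits \cite{CHH} and Hershkovits--White \cite{HW}, every embedded sphere has a unique flow, and all its singularities are spherical or cylindrical. The proof rests on the classification of shrinkers of genus zero. Because of Angenent's shrinking torus \cite{Angenent}, no such theorem holds for all surfaces of a given positive genus. We show that it does hold for many \emph{isotopy classes} of positive genus, and we find all of them.

Surfaces are smooth and embedded throughout, and closed surfaces may be disconnected. The genus is the sum of the genera of the components. A shrinker is a properly embedded surface $\Sigma\subset\R^3$ with
\[
 \vec H_\Sigma+\frac{x^\perp}{2}=0.
\]
It is asymptotically conical (AC) if $s\Sigma$ converges smoothly with multiplicity one, away from the origin, to a cone with smooth embedded link as $s\downarrow0$. A singularity is \emph{generic} if its tangent flow is a round sphere or cylinder of multiplicity one. The inner and outer flows of a surface, and the almost regular flows of \cite{BK}, are recalled in Section~\ref{sec:prelim}.

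A closed surface $M\subset\R^3$ bounds a unique compact domain. We say that $M$ \emph{separates} a two-component link if one component lies in the interior of this domain and the other lies in its complement.

\begin{theorem}\label{thm:hopf}
For a closed surface $M\subset\R^3$, the following are equivalent.
\begin{enumerate}
\item $M$ separates no Hopf link.
\item For every surface isotopic to $M$, all singularities of the outer flow are generic.
\end{enumerate}
If these conditions hold, the level set flow of $M$ does not fatten, it is the only almost regular flow starting from $M$, and its genus is nonincreasing. Moreover, if $M^j\to M$ smoothly, then the flows of $M^j$ converge to the flow of $M$ as Brakke flows, and smoothly at each of its regular times.
\end{theorem}

A connected closed surface is \emph{unknotted} if it divides $S^3=\R^3\cup\{\infty\}$ into two handlebodies, and \emph{knotted} otherwise. By Waldhausen's theorem \cite{WaldhausenHeegaard}, the unknotted surfaces of each genus form one isotopy class.

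\begin{corollary}\label{cor:tori}
The conclusions of Theorem~\ref{thm:hopf} hold for every knotted torus in $\R^3$. For each $g\ge1$, they hold in infinitely many isotopy classes of connected surfaces of genus $g$.
\end{corollary}

There is no genericity, curvature, entropy or symmetry assumption here. The same conclusions were known for an open dense set of initial surfaces \cite{CCMS,CCS,BK}. Theorem~\ref{thm:hopf} identifies the isotopy classes in which the exceptional set is empty.

In the remaining classes, we determine which singularity models occur. A \emph{Hopf graph of genus $g\ge1$} is a pair of graphs $\Gamma^+,\Gamma^-\subset\R^3$ that are spines of the two handlebodies of an unknotted surface of genus $g$. The Hopf link is the basic example with $g=1$. Separation is defined as for links. Set
\begin{equation}\label{eq:h}
 \hh(M)=\max\{g: M\text{ separates a Hopf graph of genus }g\},
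\end{equation}
with $\hh(M)=0$ if there is no such graph. Proposition~\ref{prop:compress} shows that $\hh(M)\le\genus(M)$, and that $\hh(M)=0$ exactly when $M$ separates no Hopf link.

\begin{theorem}\label{thm:genus}
Let $M\subset\R^3$ be a closed surface.
\begin{enumerate}
\item If a shrinker $\Sigma$ models a singularity of the inner or outer flow of $M$, at any time, then
\[
 \genus(\Sigma)\le\hh(M).
\]
\item Conversely, let $\Sigma$ be a compact or AC shrinker with $1\le\genus(\Sigma)\le\hh(M)$. There are a surface $M'$ isotopic to $M$ and a time $T>0$ such that the outer flow of $M'$ has tangent flow $\Sigma$ at $(0,T)$, and all its other singularities up to time $T$ are generic.
\end{enumerate}
The singularity in (2) cannot be perturbed away in families. There is a family of surfaces isotopic to $M$, parametrized by a finite-dimensional ball, such that every sufficiently close continuous family contains such a surface $M'$.
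\end{theorem}

Together with \cite{Chen,HMW}, the construction in part (2) gives the following counterpart of Theorem~\ref{thm:hopf}.

\begin{corollary}\label{cor:increase}
There is an integer $g_0$ with the following property. If $\hh(M)\ge g_0$, then some surface isotopic to $M$ has a fattening level set flow and admits almost regular flows of arbitrarily large genus.
\end{corollary}

In every large genus, therefore, the flow is well-posed in some isotopy classes and ill-posed in others.

Two questions are left open. We do not decide whether fattening occurs when $1\le\hh(M)<g_0$, in particular for unknotted tori. These classes contain surfaces with nongeneric singularities, but such a singularity need not cause fattening. Also, part (2) of Theorem~\ref{thm:genus} does not treat shrinkers of positive genus with a cylindrical end, which conjecturally do not exist. Part (1) and Theorem~\ref{thm:hopf} do not depend on that conjecture.

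We now describe the closest earlier work. White \cite{WhiteTopology} proved that loops in the complement of a level set flow can be traced back to the initial time by a homotopy, and deduced that genus does not increase; see also \cite{WhiteGenus}. The topological change in mean convex flow was studied by Colding--Kleiner \cite{CK} and White \cite{WhiteChange}. Daniels-Holgate \cite{DH} approximated flows with generic singularities by flows with surgery. Following Lawson's theorem for minimal surfaces \cite{Lawson}, unknottedness of shrinkers was proved by Mramor--Wang \cite{MW} in the compact case, and by Mramor \cite{Mramor} and Sabine Chu and Franz \cite{ChuFranz} in noncompact cases. Adrian Chun-Pong Chu and Sun \cite{ChuSun} produced genus one singularities by interpolating between tori that pinch inward and tori that pinch outward. Prescribed shrinkers were realized in closed flows, without prescribing the isotopy class, by Lee--Zhao \cite{LZ} and Chen--Lee--Sun--Zhao \cite{CLSZ}.

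\subsection{Proof ideas}

The obstruction comes from following a Hopf graph backward in time. A shrinker of genus $g$ is unknotted, so it separates a Hopf graph of genus $g$. A flow approaching this shrinker separates a very small copy of the graph. To bring the copy back to the initial time we need an isotopy, since a homotopy forgets knot types. We show that near generic singularities the Hessian of the arrival time has negative trace on every two-plane. This condition survives mollification, so the flow can be replaced by a Morse family that only compresses necks and deletes spheres. Backward in time these moves add thin tubes and small spheres, which a graph can avoid. Inner and outer flows are limits of flows with generic singularities, so the conclusion holds for them as well.

For the converse, we compress $M$ in the complement of a Hopf graph until only an unknotted surface and some spheres remain. Thus $M$ is obtained from these by adding tubes. If the tubes are thin, the flow removes them in a short time. A localized form of the obstruction shows that only generic singularities occur during this time, so the resulting surface depends continuously on parameters. Continuity is enough to apply a Wa\.zewski box argument, as in \cite{AV,Stolarski,LZ,CLSZ}, after the tubes have disappeared.

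Section~\ref{sec:prelim} collects the results on weak flows that we use and the properties of $\hh$. Section~\ref{sec:morse} treats generic singularities, and Section~\ref{sec:obstruction} proves Theorem~\ref{thm:genus}(1). Section~\ref{sec:box} contains the box argument. Section~\ref{sec:tubes} treats thin tubes and completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flows through singularities}

Let $K$ be the compact domain bounded by $M$. The \emph{outer flow} of $M$ is the boundary, in $\R^3\times[0,\infty)$, of the spacetime track of the level set flow of $K$. The \emph{inner flow} is defined in the same way from the closure of $\R^3\setminus K$; see \cite{HW}. A time is regular if it carries no singular point. We say that the flow of $M$ is \emph{generic on $[0,T]$} if all singularities of the outer flow at times at most $T$ are generic.

Almost regular flows are defined in \cite[Definition 2.6]{BK}. They are weak set flows, they are regular at almost every time, and they support unit-regular Brakke flows of multiplicity one. Let $\lambda_1$ be the entropy of the round cylinder. We use the following results.

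\begin{enumerate}
\item[(F1)] Inner and outer flows are almost regular, and their singular sets have parabolic dimension at most one. If the level set flow does not fatten, it agrees with both \cite[Theorems 1.1, 1.8 and 1.9]{BK}. Their Brakke flows are cyclic \cite{HW,CHH}, and their regular slices have genus at most $\genus(M)$ \cite{WhiteTopology,BK}.

\item[(F2)] For $t<0$, every tangent flow of an inner or outer flow is $\sqrt{-t}\,\Sigma$ with multiplicity one. Here $\Sigma$ is a smooth shrinker with finitely many ends, each smoothly asymptotic to a cone or a round cylinder \cite[Theorems 1.2 and 1.10]{BK}, \cite{Wang}. If $\Sigma$ has genus zero, it is a plane, sphere or cylinder \cite{Brendle}. There is $\delta_0>0$ such that every nongeneric singularity has Gaussian density at least $\lambda_1+\delta_0$ \cite{BW}.

\item[(F3)] The surfaces whose flows are generic for all time are dense in the smooth topology \cite[Corollary 1.4]{BK}. A sequence of almost regular flows with bounded genus and smoothly converging closed initial surfaces has a subsequence converging to an almost regular flow. The convergence is smooth at regular times of the limit \cite[Theorem 1.7]{BK}.

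\item[(F4)] Suppose that the flow of $M$ is generic on $[0,T]$. For some $T'>T$, the level set, inner and outer flows agree on $[0,T']$ and give the only almost regular flow from $M$ there \cite[Theorem 1.9]{CHH}, \cite{BK}. Each generic singularity $(x_0,t_0)$ has a mean convex neighborhood: for one of the two closed sides $K_t$ of $M_t$ and some ball $B$ about $x_0$,
\begin{equation}\label{eq:monotone}
 K_{t_2}\cap B\subset K_{t_1}\setminus M_{t_1}
 \qquad\text{for $t_1<t_2$ near $t_0$};
\end{equation}
see \cite[Theorem 1.7]{CHH}.

\item[(F5)] An ancient unit-regular cyclic integral Brakke flow in $\R^3$ with entropy at most $\lambda_1$ is a static plane, a shrinking sphere or cylinder, a translating bowl, or an ancient oval \cite[Theorem 1.2]{CHH}.
\end{enumerate}

We also use the compactness theorem and avoidance principle for Brakke flows \cite{Ilmanen} and the local regularity theorem \cite{WhiteRegularity}. The next two lemmas are known consequences of these results; compare \cite{BK,SS}.

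\begin{lemma}\label{lem:stability}
Suppose that the flow of $M$ is generic on $[0,T]$ and $M^j\to M$ smoothly. For large $j$, the flow of $M^j$ is generic on $[0,T]$. These flows converge to the flow of $M$ as Brakke flows, and smoothly at each regular time $t\le T$.
\end{lemma}
\begin{proof}
By (F1) and (F3), every subsequence of the outer flows has a further subsequence converging to an almost regular flow. By (F4), the limit is the flow of $M$ on $[0,T']$. Singular times of the flows of $M^j$ are bounded away from zero. By (F2) and upper semicontinuity of density, a limit of nongeneric singularities at times at most $T$ would have density at least $\lambda_1+\delta_0$. The flow of $M$ has no such point.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $M_t$ be the inner or outer flow of $M$. There are surfaces $M^j\to M$, with flows generic for all time, such that $M^j_t\to M_t$ smoothly for almost every $t$.
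\end{lemma}
\begin{proof}
Consider the outer flow. By (F3), we can choose $M^j\to M$ with generic flows, bounding domains $K^j$ that contain $K$ in their interiors and decrease to $K$. A subsequence of the flows converges to an almost regular flow $M^\infty_t$. The level set flows $K^j_t$ decrease to the level set flow $K_t$. Every point of the outer flow is therefore a limit of points on the flows of $M^j$, so $M_t\subset M^\infty_t$. At a regular time of the limit, smooth convergence shows that $K_t$ is the domain bounded by $M^\infty_t$. Hence $M^\infty_t=\partial K_t\subset M_t$. For the inner flow, exchange the two sides.
\end{proof}

\subsection{Hopf graphs and compressions}

We need a local version of \eqref{eq:h}. If $U\supset M$ is open, define $\hh(M,U)$ using only the Hopf graphs that lie in the interior of a smoothly embedded closed ball in $U$. Thus $\hh(M,\R^3)=\hh(M)$.

Let $D$ be an embedded disk meeting $M$ transversely and exactly along $\partial D$. To \emph{compress} $M$ along $D$ is to replace an annular neighborhood of $\partial D$ by two parallel copies of $D$. The compression is \emph{essential} if $\partial D$ bounds no disk in $M$. We say that $M$ \emph{compresses to} $S$ if $S$ is obtained from $M$ by finitely many compressions and isotopies. A \emph{move in $U$} is one of the following:
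\begin{itemize}
\item an ambient isotopy compactly supported in $U$;
\item a compression along a disk in $U$;
\item the deletion of a component that bounds a ball in $U$ containing no other component.
\end{itemize}

\begin{lemma}\label{lem:moves}
A move in $U$ increases neither the genus nor $\hh(\cdot,U)$.
\end{lemma}
\begin{proof}
The assertions about genus and about isotopies are clear. Let $S$ be obtained from $M$ by a compression. Then $M$ is isotopic in $U$ to the surface obtained from $S$ by attaching an arbitrarily thin tube along a fixed arc. A Hopf graph separated by $S$ can be moved off this arc by a small ambient isotopy. A thin enough tube then misses the graph. Attaching it changes the inside of the surface only within the solid tube, so the graph is still separated. For a deletion, replace the arc and tube by a point and a small sphere.
\end{proof}

\begin{proposition}\label{prop:compress}
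For $g\ge1$, the following are equivalent:
\begin{enumerate}
\item $\hh(M)\ge g$;
\item $M$ compresses to the disjoint union of an unknotted surface of genus $g$ and finitely many spheres;
\item $M$ separates a Hopf graph of genus $g$, which may be taken to be a Hopf link if $g=1$.
\end{enumerate}
Moreover, $\hh(M)\le\genus(M)$. If $M$ is connected, equality holds if and only if $M$ is unknotted.
\end{proposition}
\begin{proof}
Suppose that $M$ separates a Hopf graph $\Gamma=\Gamma^+\cup\Gamma^-$ of genus $k\ge g$. Then $W=S^3\setminus\Gamma$ is the product of $\R$ and a closed surface of genus $k$. Perform essential compressions in $W$ for as long as possible, along disks that miss $\infty$. The process ends, since each step lowers the sum of $2\genus-1$ over the nonspherical components. The resulting surface still separates $\Gamma$. By the usual innermost disk argument, each of its nonspherical components is incompressible in $W$.

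A generic path from $\Gamma^+$ to $\Gamma^-$ crosses some component $F$ an odd number of times. Every sphere in $W$ bounds a ball in $W$, so $F$ is not a sphere. A closed incompressible surface in the product $W$ is isotopic to a fiber \cite[Section 3]{WaldhausenLarge}. Hence $F$ is unknotted of genus $k$, and $k\le\genus(M)$. If $M$ is connected and $k=\genus(M)$, then no essential compression can have taken place, so $M=F$. This proves the last two assertions, since an unknotted surface separates its own spines.

The two components of $S^3\setminus F$ have free fundamental groups, so they contain no closed incompressible surface of positive genus. We can therefore compress all the other components to spheres in the complement of $F$. These spheres bound balls in $S^3\setminus F$. Finally, compress $F$ along $k-g$ standard meridian disks that miss the balls and $\infty$. Thus (1) implies (2).

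Suppose that (2) holds. Choose spines for the two sides of the unknotted component that miss the balls bounded by the spheres, taking circles if $g=1$. The compressed surface separates them. By the proof of Lemma~\ref{lem:moves}, $M$ separates an isotopic pair. This gives (3), which implies (1).
\end{proof}

\section{Topology through generic singularities}\label{sec:morse}

The following proposition can also be extracted from the surgery construction of \cite{DH}. We give a direct proof, which keeps track of the set $U$.

\begin{proposition}\label{prop:morse}
Suppose that the flow of $M$ is generic on $[0,T]$, that $T$ is a regular time, and that $M_t\subset U$ for $0\le t\le T$. Then $M_T$ is obtained from $M$ by finitely many moves in $U$. In particular,
\[
 \hh(M_T,U)\le\hh(M,U),\qquad \genus(M_T)\le\genus(M).
\]
\end{proposition}

Let $\cM\subset U\times[0,T]$ be the spacetime track, $\cS$ its singular set, and $\pi:\cM\to\R^3$ the projection. By \eqref{eq:monotone}, the slices are disjoint near each point of $\cS$. A point $x\in M_t$ there lies in the interior of $K_{t-\delta}$ and outside $K_{t+\delta}$ for small $\delta>0$, so every point near $x$ lies on a slice at an intermediate time. Thus $\pi$ is a local homeomorphism on a neighborhood $\cN$ of $\cS$ in $\cM$. We use $\pi$ to define Euclidean coordinates on $\cN$, and write $u$ for the time function in these coordinates.

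\begin{lemma}\label{lem:hessian}
If $\cN$ is small enough, then $u\in W^{2,\infty}_{\rm loc}(\cN)$, and $u$ is smooth with $\nabla u\ne0$ on $\cN\setminus\cS$. Moreover, there is $c>0$ such that almost everywhere
\begin{equation}\label{eq:twoconcave}
 \tr_{V}D^2u\le-c\qquad\text{for every two-plane }V\subset\R^3.
\end{equation}
\end{lemma}
\begin{proof}
We first observe that the arrival time of each nonflat flow in (F5) has, at regular points, a negative semidefinite Hessian of rank at least two. For the sphere and the cylinder the arrival times are $-|x|^2/4$ and $-(x_1^2+x_2^2)/2$. For the bowl of unit speed it is $x_3-b(x_1,x_2)$, with $D^2b>0$. On an ancient oval, let $\nu$ be the inward normal, so that $\nabla u=\nu/H$. For a tangent vector $Y$,
\[
 -H\,D^2u(H\nu+Y,H\nu+Y)=\partial_tH+2\langle\nabla H,Y\rangle+A(Y,Y)\ge0
\]
by Hamilton's Harnack inequality \cite{Hamilton}. Also $D^2u=-A/H<0$ on the tangent plane. In all four cases the trace of the Hessian on every two-plane is therefore negative.

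Now let regular points $X_i\in\cM$ converge to $X\in\cS$. Rescale about $X_i$ so that the regularity scale at $X_i$ becomes one. A subsequence converges to an ancient unit-regular cyclic flow. By Huisken's monotonicity formula, its entropy is at most the density at $X$, hence at most $\lambda_1$. The convergence is smooth near the origin, and the local regularity theorem shows that the limit is not a plane. So it is one of the four flows above.

It follows that $|H(X_i)|\to\infty$. Since $D^2u$ is invariant under parabolic rescaling, $D^2u(X_i)$ converges to the Hessian of the model. The sequence was arbitrary and $\cS$ is compact. After shrinking $\cN$, we conclude that $u$ is smooth on $\cN\setminus\cS$, that $|\nabla u|=1/|H|$ and $|D^2u|$ are bounded there, and that \eqref{eq:twoconcave} holds there.

By (F1), $\pi(\cS)$ has Hausdorff dimension at most one. Almost every line parallel to a coordinate axis misses it. Integration by parts along these lines shows that the weak first and second derivatives of $u$ are its classical derivatives off $\cS$.
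\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:morse}]
Choose a cutoff $0\le\chi\le1$ with compact support in $\cN$ and equal to one near $\cS$. Let $u_\delta$ be the mollification of $u$ in the Euclidean coordinates, and put
\[
 \widetilde u=\chi u_\delta+(1-\chi)u.
\]
For each $V$, the inequality \eqref{eq:twoconcave} is linear with constant coefficients, so it holds for $u_\delta$. On the support of $\nabla\chi$ we have $u_\delta\to u$ in $C^2$. For small $\delta$, the function $\widetilde u$ is therefore smooth and satisfies $\tr_VD^2\widetilde u\le-c/2$. Its critical points lie in the support of $\chi$. After a further compactly supported $C^2$-small perturbation, it is a Morse function with distinct critical values, and $\tr_VD^2\widetilde u<0$ for all $V$. Each critical point then has index two or three.

Replace each point $(\pi(X),u(X))$ of $\cN$ by $(\pi(X),\widetilde u(X))$. For $X$ in a compact subset of $\cN$, a vertical segment of fixed length centered at $X$ meets $\cM$ only at $X$. If $|\widetilde u-u|$ is small, the result is thus a smooth embedded hypersurface in $U\times[0,T]$, with the same initial and final slices as $\cM$. Time is a Morse function on it, with the critical points just described.

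Between critical times, the slices move by an isotopy supported in $U$. Near a critical point with value $t_0$, the Morse lemma gives coordinates on a small ball in $U$ in which the slices are
\[
 y_1^2+y_2^2\pm y_3^2=t_0-t.
\]
With the plus sign, a small sphere is deleted. With the minus sign, the surface is compressed along a disk in $\{y_3=0\}$. Both are moves in $U$, and Lemma~\ref{lem:moves} gives the inequalities.
\end{proof}

\section{The genus of a singularity}\label{sec:obstruction}

\subsection{Shrinkers separate Hopf graphs}

The next lemma is the form of unknottedness that we need; see \cite[Theorem 4.1]{ChuFranz} and the earlier results in \cite{MW,Mramor}. We include a short proof, which adapts Ilmanen's localized avoidance principle (see \cite{CCMS}) to homotopy classes of paths.

\begin{lemma}\label{lem:pi1}
Let $\Sigma$ be a shrinker and $\Omega$ the closure of a component of $\R^3\setminus\Sigma$. Every path in $\Omega$ with endpoints on $\Sigma$ is homotopic in $\Omega$, with fixed endpoints, to a path in $\Sigma$. In particular, $\Sigma$ is connected and $\pi_1(\Sigma)\to\pi_1(\Omega)$ is onto.
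\end{lemma}
\begin{proof}
Call a path essential if the conclusion fails for it, and suppose that $B_R$ contains an essential path. For $-1\le t<0$, set
\[
 \Sigma_t=\sqrt{-t}\,\Sigma,\qquad \Omega_t=\sqrt{-t}\,\Omega,\qquad
 \varrho^2=R^2-4t,\qquad \psi=\varrho^2-|x|^2.
\]
Then $(\partial_t-\Delta_{\Sigma_t})\psi=0$. Give $B_\varrho$ the hyperbolic metric $4\varrho^2\psi^{-2}|dx|^2$. The function
\[
 Z(x,y,t)=\frac{|x-y|^2}{\psi(x,t)\psi(y,t)}
\]
equals $\varrho^{-2}\sinh^2(d/2)$, where $d$ is the hyperbolic distance from $x$ to $y$. Let $d(t)$ be the infimum of the hyperbolic lengths of paths in $B_\varrho$ that are essential in $\Omega_t$, and put $z(t)=\varrho^{-2}\sinh^2(d(t)/2)$.

A path in $\overline B_\varrho$ of small Euclidean length is not essential. Hence essential paths of bounded hyperbolic length stay in a compact subset of $B_\varrho$, locally uniformly in $t$. It follows that $d(t)$ is positive, attained and continuous. A minimizer does not meet $\Sigma_t$ at an interior point, since one of the two subpaths would be essential and shorter. It is therefore a hyperbolic geodesic, orthogonal to $\Sigma_t$ at its endpoints $x,y$. Nearby geodesics with endpoints $x',y'\in\Sigma_{t'}$ are essential in $\Omega_{t'}$. Thus $Z(x',y',t')\ge z(t')$, with equality at $(x,y,t)$.

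Put $\ell=|x-y|$ and $\omega=(x-y)/\ell$. The geodesic is a circular arc or a segment, so it is preserved by Euclidean reflection in the perpendicular bisector of $x$ and $y$. This reflection takes an orthonormal basis $e_1,e_2$ of $T_x\Sigma_t$ to an orthonormal basis $e_i'=e_i-2a_i\omega$ of $T_y\Sigma_t$, where $a_i=\langle e_i,\omega\rangle$. Since the first spatial derivatives of $Z$ vanish,
\[
 |\nabla\log\psi|^2(x)=|\nabla\log\psi|^2(y)=4|a|^2/\ell^2.
\]
Let $D_i=\partial_{e_i}+\partial_{e_i'}$ in normal coordinates. Then $D_i(x-y)=2a_i\omega$ and $(\partial_t-\sum D_i^2)(x-y)=0$. Consequently
\[
 \Bigl(\partial_t-\sum_iD_i^2\Bigr)\log Z
 =\frac{8|a|^2}{\ell^2}-|\nabla\log\psi|^2(x)-|\nabla\log\psi|^2(y)=0.
\]
At the spatial minimum this gives $\partial_tZ\ge0$. The lower left Dini derivative of $z$ is therefore nonnegative, and $z$ is nondecreasing. But the dilates of our original essential path show that $z(t)\to0$ as $t\uparrow0$. This is a contradiction.
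\end{proof}

Let $\Sigma$ be a shrinker with ends as in (F2). Its mean curvature is bounded, hence so is $x^\perp$. We can fix $R$ so that $\Sigma$ is transverse to all spheres about the origin of radius at least $R$. A \emph{capping} of $\Sigma$ is a closed surface formed from $\Sigma\cap\overline B_R$ by attaching disjoint disks outside $B_R$. It has the same genus as $\Sigma$. A compact shrinker is its own capping.

\begin{proposition}\label{prop:cap}
Every capping of $\Sigma$ is unknotted. If $g=\genus(\Sigma)\ge1$, then $B_R$ contains a Hopf graph of genus $g$ whose two halves lie on opposite sides of $\Sigma$.
\end{proposition}
\begin{proof}
Let $\Omega^\pm$ be the closed sides of $\Sigma$. By transversality, the pair $(\R^3,\Sigma)$ is a product outside $B_R$. Lemma~\ref{lem:pi1} then shows that $\pi_1(\Sigma\cap\overline B_R)$ maps onto $\pi_1(\Omega^\pm\cap\overline B_R)$.

Let $F$ be a capping, with closed sides $V^\pm\subset S^3$. The capping disks cut $S^3\setminus B_R$ into balls $P_i$, each meeting $\partial B_R$ in a connected planar surface. Each $V^\pm$ is the union of $\Omega^\pm\cap\overline B_R$ and some of these balls. By van Kampen's theorem, $\pi_1(F)\to\pi_1(V^\pm)$ is onto. A compact domain in $S^3$ with connected boundary and this property is a handlebody, by a theorem of Papakyriakopoulos; see \cite{Lawson}. Thus $F$ is unknotted.

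Choose spines $\Gamma^\pm$ of $V^\pm$. Each $P_i$ is a regular neighborhood, in the handlebody containing it, of a tree joining an interior point to the centers of its capping disks. By general position the spines miss these trees. They can then be pushed out of the $P_i$, and so into $B_R$, by isotopies within the handlebodies.
\end{proof}

\subsection{The obstruction}

Theorem~\ref{thm:genus}(1) is the case $U=\R^3$ of the following statement.

\begin{proposition}\label{prop:obstruction}
Suppose that the level set flow of $M$ stays in the open set $U$ for $0\le t\le T$. If $\Sigma$ models a singularity of the inner or outer flow at a time at most $T$, then $\genus(\Sigma)\le\hh(M,U)$. In particular, if $\hh(M,U)=0$, the flow of $M$ is generic on $[0,T]$.
\end{proposition}
\begin{proof}
Take $M^j$ as in Lemma~\ref{lem:approx}. For large $j$, the surface $M^j$ is isotopic to $M$ in $U$. Its flow stays in $U$ up to time $T$, by upper semicontinuity of the level set flow. Almost every $t\le T$ is regular for all these flows and satisfies $M^j_t\to M_t$ smoothly. For such $t$ and large $j$, Proposition~\ref{prop:morse} gives
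\begin{equation}\label{eq:hmonotone}
 \hh(M_t,U)=\hh(M^j_t,U)\le\hh(M^j,U)=\hh(M,U).
\end{equation}

Let $(x_0,t_0)$ be the singular point, and suppose that $g=\genus(\Sigma)\ge1$. By (F2) and local regularity, the convergence to the tangent flow is smooth with multiplicity one at negative times. We can thus choose $t_i\uparrow t_0$ satisfying \eqref{eq:hmonotone} so that
\[
 N_i=(t_0-t_i)^{-1/2}(M_{t_i}-x_0)\longrightarrow\Sigma
\]
smoothly on compact sets.

Let $\Gamma^\pm\subset B_R$ be given by Proposition~\ref{prop:cap}. These connected graphs are disjoint from $\Sigma$, and they are joined by an arc that crosses $\Sigma$ once, transversely. The same is true with $N_i$ in place of $\Sigma$ for large $i$. Hence $M_{t_i}$ separates a Hopf graph of genus $g$ in the ball of radius $R\sqrt{t_0-t_i}$ about $x_0$. This ball lies in $U$ for large $i$, so \eqref{eq:hmonotone} gives $g\le\hh(M,U)$. The last assertion follows from Brendle's theorem in (F2).
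\end{proof}

\section{Realizing a shrinker in a family}\label{sec:box}

Let $P$ be a closed ball in a Euclidean space. An \emph{admissible family in the class of $S$} is a family $S^p=\varphi_p(S)$, $p\in P$, where the $\varphi_p$ are compactly supported diffeomorphisms of $\R^3$, isotopic to the identity and continuous in $p$ in the smooth topology.

We need a realization theorem that survives arbitrary small continuous perturbations of the initial family. The method is that of \cite{LZ,CLSZ}. Since we need this additional stability, we give the argument.

\begin{proposition}\label{prop:box}
Let $\Sigma$ be a compact or AC shrinker of genus $g\ge1$. There is an admissible family $F^p$, $p\in P$, of unknotted surfaces of genus $g$ with the following property. Every continuous family $\widetilde F^p$ that is uniformly sufficiently $C^5$-close to $F^p$ has a member whose flow $M_t$, started at $t=-1$, is smooth for $t<0$ and satisfies
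\[
 (-t)^{-1/2}M_t\longrightarrow\Sigma\qquad\text{locally smoothly as }t\uparrow0.
\]
If $\Sigma$ is AC, this flow extends to $t=0$ as a smooth embedded flow away from the origin. Near $(0,0)$ it is a normal graph over $\Sigma_t=\sqrt{-t}\,\Sigma$ whose height $k$ satisfies
\begin{equation}\label{eq:rate}
 |\nabla^jk|\le C_j\rho^{1+2\lambda-j}\quad(j\ge0),\qquad \rho(y,t)=\sqrt{|t|+|y|^2},
\end{equation}
for some $\lambda>0$.
\end{proposition}

\begin{proof}
Suppose first that $\Sigma$ is AC with cone $\cC$. Put $r=(1+|x|^2)^{1/2}$. Then $|\nabla^jA|\le C_jr^{-1-j}$, and $\Sigma$ has a tubular neighborhood of width comparable to $r$. Constants $C$ below depend only on $\Sigma$ and on fixed choices, and not on the large parameter $\varrho$.

\smallskip
\emph{Step 1: the family.}
The operator
\[
 L=\Delta_\Sigma-\tfrac12x\cdot\nabla+|A|^2+\tfrac12
\]
is self-adjoint with discrete spectrum in $L^2(\Sigma,e^{-|x|^2/4})$. We denote the norm of this space by $\norm{\cdot}$. Choose $\lambda\in(0,1/2)$ outside the spectrum of $-L$. Let $\phi_1,\dots,\phi_m$ be an orthonormal basis of eigenfunctions for the eigenvalues $\mu_i<\lambda$ of $-L$, and let $\Pi$ be the orthogonal projection onto their span. Approximating the $\phi_i$ and making a small linear correction, we obtain $\xi_i\in C_c^\infty(\Sigma)$ with
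\[
 \Pi\xi_i=\phi_i,\qquad \Bigl\|(\Id-\Pi)\sum_ip_i\xi_i\Bigr\|\le|p|\quad(p\in\R^m).
\]

Attach disjoint disks outside $B_6$ to $\cC\cap\overline B_6$, obtaining a compact set $Y$ that is a smooth embedded surface away from $0$. For large $\varrho$, let $F$ agree with $\Sigma$ in $B_{5\varrho}$ and with $\varrho Y$ outside $B_{6\varrho}$. In between, cut off the height of $\Sigma$ over $\cC$. Then $\varrho^{-1}F\to Y$ smoothly away from $0$ as $\varrho\to\infty$, and $F$ is unknotted by Proposition~\ref{prop:cap}. Set
\[
 \eta=\varrho^{-2},\qquad P=\{p\in\R^m:|p|\le\eta/2\},
\]
and let $F^p$ be the normal graph of $\sum p_i\xi_i$ over $F$. This is an admissible family. We consider flows starting at $t=-1$ from graphs of $\sum p_i\xi_i+w$, where $\norm w_{C^5}$ is as small as we wish in terms of $\varrho$.

\smallskip
\emph{Step 2: the exterior and the graph equation.}
At scale $\varrho$, the time interval $[-1,0]$ has length $\eta$. Apply pseudolocality \cite[Theorem 1.5]{INS} and interior estimates \cite{EH}. As long as the flow is smooth and $t<0$, the part starting outside $B_{\varrho/2}$ satisfies $|\nabla^jA|\le C\varrho^{-1-j}$ for $j\le3$, and the rest stays in $B_{3\varrho/4}$. The exterior part therefore moves by $O(\eta)$ in the scale-invariant $C^2$ norm. The same holds for $\Sigma_t$.

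Put $\tau=-\log(-t)$, and write $f(\cdot,\tau)$ for the normal height of $(-t)^{-1/2}M_t$ over $\Sigma$. With
\[
 [f]=r^{-1}|f|+|\nabla f|+r|\nabla^2f|,
\]
we have shown that
\begin{equation}\label{eq:exterior}
 [f]\le C\eta\qquad\text{for }\varrho e^{\tau/2}\le|x|\le4\varrho e^{\tau/2}.
\end{equation}

The vector $\mathbf N=\nu-(\Id-fA)^{-1}\nabla f$ is normal to the graph, and the rescaled flow equation is $f_\tau=\langle\vec H+\frac12(x+f\nu),\mathbf N\rangle$. Differentiating the shrinker equation gives $|A(x^T)|=2|\nabla H|\le Cr^{-2}$, which controls the nonlinear part of the position term. Thus, where $[f]\le\eps$ for a fixed small $\eps$,
\begin{equation}\label{eq:graph}
 f_\tau=Lf+Q,\qquad |Q|\le Cr^{-1}[f]\,\bigl(r^{-1}|f|+|\nabla f|\bigr).
\end{equation}

Fix a cutoff $\chi$ equal to one on $[0,2]$ and to zero on $[3,\infty)$. Define
\[
 v=\chi\bigl(|x|e^{-\tau/2}/\varrho\bigr)f,\qquad
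 a_i=e^{\lambda\tau}\langle v,\phi_i\rangle,\qquad
 \beta=e^{\lambda\tau}\norm{(\Id-\Pi)v}.
\]
Let $\tau_*\in(0,\infty]$ be the largest time such that, on $[0,\tau_*)$, the flow is smooth, consists of the exterior part and a graph over $\Sigma\cap\{|x|\le4\varrho e^{\tau/2}\}$, and satisfies
\begin{equation}\label{eq:box}
 [f]<\eps,\qquad |a|<\eta,\qquad \beta<\eta.
\end{equation}

\smallskip
\emph{Step 3: pointwise estimates.}
We claim that, for $\tau<\tau_*$,
\begin{equation}\label{eq:pointwise}
 [f]\le C\eta e^{-\lambda\tau}r^{2\lambda}.
\end{equation}
By \eqref{eq:graph}, we may write $Q=b\cdot\nabla f+cf$ with $|b|\le Cr^{-1}$ and $|c|\le Cr^{-2}$. Let
\[
 G=e^{-\lambda\tau}\bigl(|x|^{1+2\lambda}-|x|^{2\lambda}\bigr).
\]
Since $L|x|^s=\frac{1-s}2|x|^s+O(|x|^{s-2})$, there is a fixed $R_0\ge2$ such that
\[
 (\partial_\tau-L-b\cdot\nabla-c)G\ge e^{-\lambda\tau}\bigl(\tfrac12|x|^{2\lambda}-C|x|^{2\lambda-1}\bigr)>0
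 \qquad(|x|\ge R_0).
\]
For $|x|\le R_0$, the $L^2$ bounds in \eqref{eq:box}, the initial bound $|f|\le C\eta$, and the local boundedness estimate for linear parabolic equations give $|f|\le C\eta e^{-\lambda\tau}$. Together with \eqref{eq:exterior}, this gives $|f|\le C\eta G$ on the parabolic boundary of $\{R_0\le|x|\le\varrho e^{\tau/2}\}$. The maximum principle extends this bound to the whole region. In the original variables, the height $k$ over $\Sigma_t$ therefore satisfies
\begin{equation}\label{eq:height}
 |k|\le C\eta\rho^{1+2\lambda}.
\end{equation}

For $|y|\le\varrho$, consider the backward parabolic cylinder at $(y,t)$ whose radius is a small fixed multiple of $\rho(y,t)$, truncated at $t=-1$. There $M_t$ and $\Sigma_t$ are graphs over a common plane. By \eqref{eq:box}, the initial bounds and interior regularity, their scale-invariant parabolic $C^{2,\alpha}$ norms are bounded. The difference of the two graph functions solves a homogeneous linear uniformly parabolic equation. Schauder estimates and \eqref{eq:height} give $[f]\le C\eta\rho^{2\lambda}$. If the cylinder reaches $t=-1$, we also use that $\rho$ is bounded below there and that the initial height is $O(\eta)$ in the scale-invariant $C^3$ norm. Since $\rho=e^{-\tau/2}r$, this estimate and \eqref{eq:exterior} prove \eqref{eq:pointwise}.

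In particular, $[f]\le C\varrho^{2\lambda-2}<\eps/2$ for large $\varrho$. If $\tau_*$ is finite, the flow and its graph representation continue past $\tau_*$.

\smallskip
\emph{Step 4: the exit map.}
The terms involving derivatives of the cutoff have size at most $C\eta r$ and are supported in $|x|\ge2\varrho e^{\tau/2}$. Their weighted norm is at most $C\eta\exp(-\varrho^2e^\tau/4)$. Hence \eqref{eq:graph} and \eqref{eq:pointwise} give
\[
 \norm{v_\tau-Lv}\le C\eta^2e^{-\lambda\tau}.
\]
Project this equation, and use Duhamel's formula and the spectral gap at $\lambda$ on the complement of the range of $\Pi$. For large $\varrho$ we obtain
\begin{equation}\label{eq:ode}
 a_i'=(\lambda-\mu_i)a_i+O(\eta^2),\qquad
 \beta(\tau)\le\beta(0)+C\eta^2\le\tfrac34\eta.
\end{equation}
Thus $\tau_*<\infty$ forces $|a(\tau_*)|=\eta$. Since $\lambda-\mu_i>0$, the derivative of $|a|$ at that time is positive. By smooth dependence on initial data, $\tau_*$ is a continuous function of the initial surface with values in $(0,\infty]$.

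For the family $\widetilde F^p$ and $\sigma>0$, define the continuous map
\[
 \Phi_\sigma:P\to\R^m,\qquad \Phi_\sigma(p)=a\bigl(\min\{\sigma,\tau_*\}\bigr).
\]
We have $a(0)=p+O(\eta^2)$. If $|p|=\eta/2$, then \eqref{eq:ode} gives $\tau_*\le C$ and $a_i(\tau)=e^{(\lambda-\mu_i)\tau}p_i+O(\eta^2)$ up to that time. Therefore
\[
 \langle\Phi_\sigma(p),p\rangle\ge\tfrac14\eta^2-C\eta^3>0\qquad(p\in\partial P).
\]
By Brouwer's theorem, $\Phi_\sigma$ has a zero, and $\tau_*>\sigma$ at a zero. The sets $\{p\in P:\tau_*\ge\sigma\}$ are thus nonempty, compact and nested. Some $p$ has $\tau_*=\infty$.

For this $p$, estimate \eqref{eq:pointwise} gives convergence to $\Sigma$. The curvature is bounded away from the origin, so the flow extends smoothly there to $t=0$. It remains embedded, since it consists of a small graph over $\Sigma_t$ and an exterior part close to $\varrho Y$. Higher interior estimates applied to \eqref{eq:height} give \eqref{eq:rate}.

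If $\Sigma$ is compact, take $F=\Sigma$ and $v=f$, and let $\eta$ be a small parameter. There is no exterior part, and \eqref{eq:pointwise} follows from local boundedness and Schauder estimates alone. Step 4 is unchanged.
\end{proof}

\section{Thin tubes and proofs of the main results}\label{sec:tubes}

\subsection{Compressions performed by the flow}

The following is a converse to Proposition~\ref{prop:morse} for families.

\begin{proposition}\label{prop:tubes}
Suppose that $M$ compresses to $S$, and let $S^p$, $p\in P$, be an admissible family in the class of $S$. There are times $t_j\to0$ and admissible families $M^{j,p}$ in the class of $M$ such that:
\begin{enumerate}
\item the flow of $M^{j,p}$ is generic on $[0,t_j]$, and $t_j$ is a regular time;
\item the slice $M^{j,p}_{t_j}$ depends continuously on $p$;
\item $M^{j,p}_{t_j}\to S^p$ smoothly as $j\to\infty$, uniformly in $p$.
\end{enumerate}
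\end{proposition}
\begin{proof}
Property (2) follows from (1) by Lemma~\ref{lem:stability}.

Suppose first that there is just one compression. Then $M$ is isotopic to the surface $M^\delta$ obtained from $S$ by attaching a tube of radius $\delta$ along a fixed arc $\gamma$. We smooth the junctions at scale $\delta$, so that the area measure of $M^\delta$ converges to that of $S$ as $\delta\downarrow0$. Let $U$ be an open regular neighborhood of $S\cup\gamma$. We claim that
\begin{equation}\label{eq:localzero}
 \hh(M^\delta,U)=0
\end{equation}
for small $\delta$.

Use homology and linking numbers with $\Z_2$ coefficients. The union of $S$ and the solid tube is a deformation retract of $U$, and it is obtained from $M^\delta$ by attaching one thickened disk. Hence the kernel of $H_1(M^\delta)\to H_1(U)$ is generated by the meridian of the tube. The intersection form of $M^\delta$ vanishes on this kernel.

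If \eqref{eq:localzero} fails, some ball $B\subset U$ contains a cycle $a$ inside $M^\delta$ and a cycle $b$ outside $M^\delta$ with $\lk(a,b)=1$. Choose two-chains $D_a,D_b\subset B$, transverse to $M^\delta$, with boundaries $a,b$. The cycles
\[
 \alpha=D_a\cap M^\delta,\qquad \beta=D_b\cap M^\delta
\]
lie in $B$, so they belong to the kernel. Cutting the chains along $M^\delta$ shows that $\alpha$ is homologous to $a$ on the inside and bounds on the outside, and that $\beta$ is homologous to $b$ on the outside. Let $\alpha^{\rm in}$ and $\alpha^{\rm out}$ be the two push-offs of $\alpha$. Then
\[
 \alpha\cdot\beta=\lk(\alpha^{\rm in},\beta)+\lk(\alpha^{\rm out},\beta)=\lk(a,b)+0=1.
\]
This contradiction proves \eqref{eq:localzero}.

Write $S^p=\varphi_p(S)$, and put $M^{\delta,p}=\varphi_p(M^\delta)$. By compactness of $P$ and comparison with spheres, there is $t_0>0$ such that the level set flow of $M^{\delta,p}$ stays in $\varphi_p(U)$ on $[0,t_0]$, for all $p$ and all small $\delta$. By \eqref{eq:localzero} and Proposition~\ref{prop:obstruction}, these flows are generic on $[0,t_0]$. Decrease $t_0$ so that all the flows $S^p_t$ are smooth on $[0,t_0]$.

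Let $\delta_i\to0$ and $p_i\to p$. A subsequence of the flows of $M^{\delta_i,p_i}$ converges to a unit-regular integral Brakke flow whose initial measure is the area measure of $S^p$. By avoidance, it is supported in the smooth flow $S^p_t$. By the monotonicity formula, its multiplicity is at most one.

No component disappears at time zero. Indeed, near a point of that component away from $\varphi_p(\gamma)$, choose small balls on its two sides. The flows of $M^{\delta_i,p_i}$ separate the evolutions of these balls for a time independent of $i$. Unit regularity now shows that the limit is all of $S^p_t$, with multiplicity one.

By local regularity, each fixed $t\in(0,t_0)$ is a regular time of the flow of $M^{\delta,p}$ for small $\delta$, and $M^{\delta,p}_t\to S^p_t$ smoothly. Both statements are uniform in $p$, because the sequence $p_i$ was arbitrary. Choosing $t_j\to0$ and then $\delta_j$ sufficiently small proves the proposition for one compression.

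For several compressions, argue by induction. Let $N$ be the result of the first one. Take families $N^{j,p}$ and times $s_j$ as in the proposition for $N$ and $S$. For fixed $j$, the case already proved gives families in the class of $M$ whose flows are generic for an arbitrarily short time and are then arbitrarily close to $N^{j,p}$. By Lemma~\ref{lem:stability} and compactness of $P$, these flows remain generic for a further time $s_j$, and they end at regular slices arbitrarily close to $N^{j,p}_{s_j}$. A diagonal choice completes the proof.
\end{proof}

\subsection{The main results}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Part (1) was proved in Proposition~\ref{prop:obstruction}. For part (2), let $F^p=\varphi_p(F)$ be the family of Proposition~\ref{prop:box}. By Proposition~\ref{prop:compress} and Waldhausen's theorem, $M$ compresses to a surface $S$ consisting of $F$ and some spheres. Apply Proposition~\ref{prop:tubes} to $S^p=\varphi_p(S)$.

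For large $j$, the slice $M^{j,p}_{t_j}$ consists of spheres and a component $\widetilde F^p$, and the family $\widetilde F^p$ satisfies the hypothesis of Proposition~\ref{prop:box}. Take the parameter $p$ provided by that proposition, and set
\[
 M'=M^{j,p},\qquad T=t_j+1.
\]
The flow of $M'$ is generic on $[0,t_j]$. After time $t_j$ its components evolve independently and stay a positive distance apart, by the avoidance principle. The spheres have only generic singularities, by Proposition~\ref{prop:obstruction}. The remaining component is smooth up to time $T$ except at $(0,T)$, where its tangent flow is $\Sigma$.

Finally, consider a continuous family sufficiently close to $M^{j,p}$. By Lemma~\ref{lem:stability}, its flows are generic on $[0,t_j]$, and their slices at time $t_j$ form a continuous family close to $M^{j,p}_{t_j}$. The same argument applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
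If $M$ separates no Hopf link, then $\hh(M)=0$ by Proposition~\ref{prop:compress}. The same holds for every isotopic surface, so Proposition~\ref{prop:obstruction} gives (2). Nonfattening and uniqueness follow from (F4). Monotonicity of genus follows from Proposition~\ref{prop:morse}, applied between two regular times. Continuous dependence is Lemma~\ref{lem:stability}.

If $M$ separates a Hopf link, then $\hh(M)\ge1$. Theorem~\ref{thm:genus}(2), applied to Angenent's torus, gives an isotopic surface with a nongeneric singularity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tori}]
For a knotted torus, Proposition~\ref{prop:compress} gives $\hh(M)<\genus(M)=1$.

Now take nontrivial knots $K_1,\dots,K_g$ in disjoint balls, and let $V$ be the standard boundary connected sum of their tubular neighborhoods. Suppose that $\partial V$ separates a Hopf link. The component $a\subset V$ has linking number $\pm1$ with a curve outside $V$. Its class in $H_1(V;\Z)=\Z^g$ therefore has a nonzero coordinate, say the $i$th.

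Enclose the other summands in a ball attached to the $i$th summand along a disk. This places $V$ in a solid torus with core $K_i$, in which $a$ has nonzero winding number. So $a$ is a satellite of $K_i$, and is a nontrivial knot \cite[Chapter 4]{Rolfsen}. But the components of a Hopf link are unknotted. Hence Theorem~\ref{thm:hopf} applies to $\partial V$.

The fundamental group of $\R^3\setminus V$ is the free product of the groups of the $K_i$. Varying the knots gives infinitely many isotopy classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:increase}]
By \cite{HMW}, there is a nonflat AC shrinker $\Sigma$ whose cone $\cC$ is also the asymptotic cone of connected expanders $E$ of arbitrarily large genus. Put $g_0=\genus(\Sigma)$, which is positive by (F2). If $\hh(M)\ge g_0$, construct $M'$ and $T$ for this shrinker as in the proof of Theorem~\ref{thm:genus}.

By \eqref{eq:rate}, the singular component at time $T$ is smooth and embedded away from the origin, and near the origin it is a graph over $\cC$ with $|\nabla^jk|\le C_j|y|^{1+2\lambda-j}$. This is the hypothesis of \cite[Theorem 1.1]{Chen}. For each $E$, that theorem gives a smooth closed flow out of this component whose forward rescalings converge to $\sqrt t\,E$.

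The argument of \cite[Section 5]{Chen} shows that the joined flow is almost regular and that its genus changes by $\genus(E)-\genus(\Sigma)$. About the incoming flow, that argument uses smooth convergence away from the origin, bounded area ratios, the graph representation over $\Sigma_t$, the bound $|A|\le C/\rho$, and a tubular neighborhood of width $c\rho$. These follow from Proposition~\ref{prop:box} and the monotonicity formula. Adding the flows of the spherical components, which stay a positive distance away, gives almost regular flows from $M'$ of arbitrarily large genus.

All these flows lie in the level set flow of $M'$. If that flow did not fatten, then by (F1) almost every slice would be a smooth surface of genus at most $\genus(M')$. It could not contain closed surfaces of larger genus. Hence it fattens.
\end{proof}

\end{document}
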